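# Nodal sets of infinite measure for Dirichlet eigenfunctions in Lipschitz domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** The upper bound in Yau's conjecture on nodal sets is shown to fail for the Dirichlet Laplacian in Lipschitz domains of $\mathbb R^n$, for every $n\ge3$. A bounded Lipschitz domain is constructed whose second eigenfunction has a nodal set of infinite $(n-1)$-dimensional measure. Hence the smallness of the Lipschitz constant in the theorem of Logunov, Malinnikova, Nadirashvili and Nazarov cannot be dropped. The part of the nodal set at distance larger than $r$ from the boundary can have measure exceeding any prescribed power of $1/r$, and growth faster than every power is impossible.

*Keywords:* nodal sets, Dirichlet eigenfunctions, Lipschitz domains, Yau's conjecture.

## 1. Introduction

The subject of this paper is the zero set of solutions to the eigenvalue problem
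$$
\begin{cases}-\Delta u=\lambda u&\text{in }\Omega\\ u=0&\text{on }\partial\Omega .\end{cases}\tag{1.1}
$$
Here $\Omega\subset\mathbb R^n$ is a bounded Lipschitz domain, namely a bounded connected open set which, near each boundary point and in suitable coordinates, is the region above a Lipschitz graph. The eigenvalues are denoted by $\lambda_1(\Omega)<\lambda_2(\Omega)\le\cdots$. An eigenfunction $u$ is real analytic, so its nodal set $Z(u)=\{x\in\Omega:u(x)=0\}$ has finite measure $\mathcal H^{n-1}$ on compact subsets of $\Omega$. In this setting, the upper bound conjectured by Yau [Ya] reads
$$
\mathcal H^{n-1}(Z(u))\le C(\Omega)\sqrt\lambda .\tag{1.2}
$$

We address the question whether (1.2) holds in every Lipschitz domain, and answer it in the negative for $n\ge3$. The failure does not concern the dependence on $\lambda$: the left-hand side can be infinite, already for the second eigenfunction.

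Donnelly and Fefferman proved Yau's conjecture on real analytic manifolds [DF1], including those with analytic boundary [DF2]. On closed smooth manifolds, Logunov [Lo1, Lo2] obtained a polynomial upper bound and the sharp lower bound. For Euclidean domains, Logunov, Malinnikova, Nadirashvili and Nazarov [LMNN] established (1.2) when $\partial\Omega$ is of class $C^1$, or Lipschitz with a sufficiently small local constant. Variable coefficients are treated in [Ga], and Zhu and Zhuge [ZZ] covered quasiconvex Lipschitz domains, which include the convex ones. These results leave general Lipschitz domains open. To our knowledge, even the finiteness of $\mathcal H^{n-1}(Z(u))$ was undecided there.

The obstacle is the behaviour of Almgren's frequency near the boundary. It is bounded in convex and in $C^{1,\rm Dini}$ domains [AEK, AE, KN]. When the Lipschitz constant is small, it can grow only slowly from one scale to the next, a fact which underlies both [LMNN] and Tolsa's uniqueness theorem [To]. In the domains constructed below, the frequency at distance $r$ from an edge grows like an arbitrarily large power of $1/r$.

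Our construction bears some resemblance to the method of Breit, Cianchi, Diening and Schwarzacher [BCDS] for global Schauder estimates. They flatten the boundary in coordinates chosen anew at each scale, reflect the solution, and treat the oscillation of the boundary at that scale as an error in an iteration. A planar conformal map shows that these errors do accumulate when a smallness condition is violated. Here, a similar accumulation produces growth. At each scale, our domain is a small perturbation of a slab in coordinates adapted to that scale, and the perturbations are arranged so that their effects add up.

Two ideas come from earlier work. The passage from one separated solution to another, at places where the first one dominates, goes back to the counterexamples of Pliś [Pl], Miller [Mi] and Meshkov [Me]. Small openings were used to shape a second eigenfunction in [HHN].

## 2. Main results

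For $r>0$, set $Z_r(u)=\{x\in Z(u):\operatorname{dist}(x,\partial\Omega)>r\}$.

**Theorem 2.1 [Nodal sets of infinite measure].** *Let $n\ge3$ and $\beta>0$. There exists a bounded Lipschitz domain $\Omega\subset\mathbb R^n$ such that $\lambda_2(\Omega)$ is simple and the corresponding eigenfunction $u$ satisfies*
$$
\mathcal H^{n-1}(Z_r(u))\ge r^{-\beta}\tag{2.1}
$$
*for all sufficiently small $r$. In particular, $\mathcal H^{n-1}(Z(u))=\infty$.*

Thus (1.2) fails in Lipschitz domains, whatever function of $\lambda$ replaces $\sqrt\lambda$. The next statement, a consequence of standard interior estimates, shows that powers of $1/r$ are the correct scale in (2.1).

**Proposition 2.2 [Sharpness].** *Let $u$ be a Dirichlet eigenfunction in a bounded Lipschitz domain. There exist $\beta,C>0$ such that $\mathcal H^{n-1}(Z_r(u))\le Cr^{-\beta}$ for $r\in(0,1)$.*

**Remark 2.3.** The construction needs three variables, and nothing is asserted about planar domains.

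Let us outline the proof of Theorem 2.1. The core of the domain is a thin wedge $\{0<y<H(x),\ 0<w<\pi\}$ in $\mathbb R^3$, where $H$ is an increasing staircase. In it, the eigenfunction is modelled on $\operatorname{Im}e^{F(x+iy)}\sin w$, with $F$ holomorphic. Most of the wall $y=H(x)$ follows nodal lines of this function. At each step, however, the wall crosses many of them, so that the number of nodal lines in the wedge increases towards the edge.

On the crossing arcs the boundary condition is violated. We therefore add an auxiliary wave, rapidly oscillating in $w$, which is emitted at the step and dominates on the crossing arc. The sum violates the boundary condition only by an amount exponentially smaller than its normal derivative (Section 3). A linear correction turns it into an exact solution vanishing on a nearby Lipschitz surface (Section 4). Finally, the wedge is joined to two chambers through small openings (Section 5).

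## 3. An approximate solution near an edge

Until the end of Section 5 we work in $\mathbb R^3$, with coordinates $(x,y,w)$. We set $z=x+iy$ and
$$L=\Delta+1 .$$
We fix a smooth even function $\vartheta:\mathbb R\to[0,1]$, equal to $1$ on $[-1,1]$ and supported in $(-2,2)$. By elliptic estimates we mean the interior and boundary Schauder estimates, and the $C^{1,1/2}$ estimates for bounded right-hand sides [GT, Chapter 6 and Section 8.11].

### 3.1. Choice of coordinates and of the boundary

We first describe one step. For $\eta>1$ and $s=t+i\sigma$, let
$$G_\eta(s)=-\frac\eta\pi\log\big(1+e^{-\pi s/\eta}\big).$$
This function is holomorphic in $\{|\sigma|<\eta\}\cup\{t>0\}$ and real on the real axis. It satisfies $G_\eta(s)=s+G_\eta(-s)$ for $|\sigma|<\eta$. Its derivative $(1+e^{\pi s/\eta})^{-1}$ has negative imaginary part for $0<\sigma<\eta$. Hence $t\mapsto\operatorname{Im}G_\eta(t+i)$ decreases from $1$ to $0$.

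Set $K=3\beta+8$ and
$$G(s)=G_\eta(s)+KG_2(s+B),\qquad Y(t)=\operatorname{Re}\big(G(i)-G(t+i)\big)+(K+2)t-4 .$$
Fix $B>1$ so large that, for every $\eta\in(1,2]$,
$$\operatorname{Im}G(-1+i)\le\tfrac32,\qquad \operatorname{Im}G(-2B+i)\ge K+\tfrac12 .\tag{3.1}$$
As $\eta\to1$, $\operatorname{Re}G(i)$ tends to $+\infty$, whereas $G(t+i)$ stays bounded for $t\in[-2B,-1]$. We can therefore fix $\eta\in(1,2]$ such that
$$Y\ge4\quad\text{on }[-2B,-1].\tag{3.2}$$
Since $Y(0)=-4$ and $G(t+i)=(K+1)t+O(1)$ as $t\to-\infty$, there exist $C$, $B'>2B$ and $t_*\in(0,1)$ such that
$$Y(t)\le C+t\quad\text{for }t\le0,\qquad Y\le-3\quad\text{on }(-\infty,-B']\cup[-t_*,0].\tag{3.3}$$
Finally, choose a smooth function $\ell$, with $\ell=1$ on $(-\infty,-2B]$ and $\ell=0$ on $[-1,\infty)$, such that
$$\varpi(t)=(K-2)\ell(t)-\operatorname{Im}G(t+i)$$
has positive derivative everywhere. This is possible because $\varpi'>0$ on the two half-lines, and $\varpi(-2B)\le-\frac52<-\frac32\le\varpi(-1)$ by (3.1).

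In Sections 3 and 4, the constants $c,C$ and those implicit in $O(\cdot)$ depend only on the choices made so far. Four more parameters are chosen in the following order: $\varepsilon$ small, and then $R$, $T$, $k$, each large in terms of its predecessors. Put
$$q=1-3\varepsilon,\qquad\kappa=1+(K+1)\varepsilon,\qquad S=3\varepsilon T,\qquad X=T+R,$$
and define $\alpha$ by $q^{-\alpha}=\kappa q$. As $\varepsilon\to0$ one has $\alpha\to(K-2)/3=\beta+2$, so we may assume that $\alpha>\beta+1$.

The variable $x$ ranges in $(0,X+30]$. The width of the wedge and the number of oscillations across it will be comparable to
$$h(x)=x/T\qquad\text{and}\qquad N(x)=k\,h(x)^{-\alpha}.$$
Note that $N\ge k/2$ and $1/h\le N$. For $j\ge0$, set
$$h_j=q^j,\qquad x_j=Th_j,\qquad k_j=k\kappa^j,\qquad N_j=k_jh_j=N(x_j).$$
The coordinates adapted to the $j$-th scale are
$$s_j=t_j+i\sigma_j=(z-x_j)/h_j .$$
Let $I_j$ be the interval of those $x$ for which $x_j$ is a nearest point of the sequence $(x_i)$. Let $n_j$ be an element of $2\pi\mathbb Z$ nearest to $N_j$, and define
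$$F(z)=kz+\varepsilon\sum_{j\ge0}N_jG(s_j),\qquad\Theta(x)=n_0+\sum_{j\ge0}(n_{j+1}-n_j)\ell(t_j).$$
We call $\{-2B\le t_j\le-1\}$ the *crossing intervals*. Outside them, $\Theta\in2\pi\mathbb Z$.

**Lemma 3.1.** *The function $F$ is holomorphic for $|y|<\eta^{1/3}h(x)$, and there*
$$F'(z)=k_j\big(1+\varepsilon G'(s_j)+O(e^{-S/2})\big)\quad\text{if }x\in I_j.\tag{3.4}$$
*The equation $\operatorname{Im}F(x+iH_0(x))=\Theta(x)$ defines a smooth function $H_0=h(1+O(\varepsilon))$. It satisfies $|H_0^{(i)}|\le C_ih^{1-i}$ and*
$$c_0\le H_0'\le C\varepsilon,\tag{3.5}$$
*where $c_0>0$ is independent of $k$.*

*Proof.* Let $x\in I_j$. Then $|t_j|\le S$, $t_i\le-S/2$ for $i<j$, and $t_i\ge\max\{\frac12,i-j-1\}S$ for $i>j$. Moreover, $|\sigma_i|\le\eta^{2/3}$ for $i\le j+2$. Hence
$$|G(s_i)|+|G'(s_i)|\le Ce^{-\pi t_i/2}\quad(i>j),\qquad|G'(s_i)-(K+1)|\le Ce^{-\pi|t_i|/2}\quad(i<j).$$
Since $k+\varepsilon(K+1)\sum_{i<j}k_i=k_j$, the series converges and (3.4) holds.

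The function $y\mapsto\operatorname{Im}F(x+iy)$ vanishes at $0$ and has derivative $k_j(1+O(\varepsilon))$, while $\Theta=N_j(1+O(\varepsilon))$. This defines $H_0$. The bounds on its derivatives follow from Cauchy's estimates and the identity
$$H_0'=\frac{\Theta'-\operatorname{Im}F'}{\operatorname{Re}F'} .$$
As $n_{j+1}-n_j=N_j((K-2)\varepsilon+O(\varepsilon^2))$, we obtain $H_0'=\varepsilon\varpi'(t_j)+O(\varepsilon^2)$. This gives the upper bound in (3.5), and the lower bound on the crossing intervals.

Elsewhere $\Theta'=0$. In the sum $-\operatorname{Im}F'=-\varepsilon\sum_ik_i\operatorname{Im}G'(s_i)$, the terms with $i\le j+2$ are positive. The term with $i=j$ is at least $c\varepsilon k_je^{-\pi S/2}$, owing to the summand $G_2$ in $G$. The terms with $i\ge j+3$ add up to $O(\varepsilon k_je^{-\pi S})$. Thus $H_0'\ge c\varepsilon e^{-\pi S/2}$. ∎

We move this curve slightly outwards, so that the exact nodal surface will later be found inside the domain. Let $\theta$ be smooth, with $0\le\theta\le1$, $\theta=1$ for $x\le X+20$ and $\theta=0$ for $x\ge X+21$. Set
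$$d=\theta e^{-\varepsilon N},\qquad H=H_0+d,\qquad\Phi(x)=\operatorname{Re}F(x+iH(x)),$$
$$\Omega_0=\{0<x<X+30,\ 0<y<H(x),\ 0<w<\pi\}.$$
The function $H$ satisfies the bounds of Lemma 3.1, with $c_0/2$ in place of $c_0$. We denote by $\Sigma$ the wall $y=H(x)$, parametrized by $(x,w)$, and by $\Gamma$ the open face $x=X+30$. Functions on $\Omega_0$ are extended to be odd in $y$, and odd and $2\pi$-periodic in $w$.

By (3.4),
$$\frac N{2h}\le\Phi'\le\frac{2N}h,\tag{3.6}$$
$$\Phi(x)-\Phi(x_j)=N_j\Big(t_j+\varepsilon\operatorname{Re}\big(G(t_j+i)-G(i)\big)+O(\varepsilon^2)\Big)\quad\text{if }|t_j|\le R.\tag{3.7}$$
Since $N'=-\alpha N/(Th)$, inequality (3.6) implies that $e^{\Phi+4N}\to0$ as $x\to0$.

### 3.2. The auxiliary waves

The letter $\Lambda$ will stand for a factor of the form
$$\Lambda=e^{C\varepsilon^2N(x)},$$
where $C$ may change from line to line. As $k$ is chosen last, $\Lambda$ absorbs fixed powers of $N$ and constants independent of $k$ and $x$. Only finitely many values of $C$ occur, so we may assume that $\Lambda\le e^{\varepsilon N/100}$ throughout.

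**Proposition 3.2.** *There exist integers $m_j\in[k_j,2k_j]$, smooth functions $V_j(x,y)$ supported in $\{|t_j|<R\}$ and vanishing for $y=0$, and a continuous function $A(x)$ with the following properties. One has $e^\Phi\le A\le e^{\Phi+N}$, $|(\log A)'|\le2N/h$ a.e., and $A=e^\Phi$ outside the intervals $\{|t_j|<R\}$. The function*
$$U=\operatorname{Im}e^F\,\sin w+\sum_{j\ge0}V_j\sin(m_jw)$$
*satisfies:*

*(i) $|U|\le e^{\Phi+4N}$ in $\Omega_0$, and $|D^iU|\le\Lambda A$ for $i\le3$ and $H-N^{-2}\le y\le H$;*

*(ii) on $\Sigma$, for $x\in I_j$, one has $\partial_yU=a(x)\sin w+b(x)\sin(m_jw)$ with $|a|+|b|\ge A/\Lambda$;*

*(iii) $|U-d\,\partial_yU|\le\Lambda\,d\,e^{-\varepsilon N}A$ on $\Sigma$;*

*(iv) $|LU|\le e^{\Phi-100N}$ in $\Omega_0$, and $LU=0$ for $x\ge X$.*

The waves $V_j$ are built from the next lemma. Fix $j$, write $(t,\sigma)$ for $(t_j,\sigma_j)$, and put
$$\gamma(t)=\frac{H(x_j+h_jt)}{h_j},\qquad m_j=\big\lceil k_j(1+(K+2)\varepsilon)\big\rceil,\qquad M=h_j\sqrt{m_j^2-1}.$$
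Thus $M=N_j(1+(K+2)\varepsilon)+O(1)$.

**Lemma 3.3.** *Let $v$ solve $\Delta v=M^2v$ in $\{|t|<R,\ 0<\sigma<\gamma(t)\}$, with $v=\vartheta(Mt)$ on the upper boundary and $v=0$ on the rest of the boundary. Then*
$$|D^iv|\le C_iM^ie^{-M|t|}\quad\text{for }|t|\le R-1,\tag{3.8}$$
$$-\partial_\sigma v(t,\gamma(t))\ge e^{-M|t|}/\Lambda\quad\text{for }-B'\le t\le-t_*.\tag{3.9}$$

*Proof.* Comparison with $e^{2\pm Mt}$ gives $0<v\le e^{2-M|t|}$. Elliptic estimates at scale $1/M$ then yield (3.8).

Let $\varrho=\sqrt M(\gamma(t)-\sigma)$ and $M'=M(1+C_1\varepsilon^2)$. Consider $\psi=e^{M't}\sin^2\varrho$ in the layer $\{-R<t<0,\ 0<\varrho<\pi\}$. Since $|\gamma'|\le C\varepsilon$ and $|\gamma''|\le C$,
$$e^{-M't}(\Delta-M^2)\psi\ge(M'^2-M^2-4M)\sin^2\varrho-C\varepsilon M^{3/2}|\sin\varrho\cos\varrho|+2M\cos^2\varrho .$$
The right-hand side is nonnegative for a suitable constant $C_1$.

We have $v(0,\gamma(0))=1$ and $|\nabla v|\le CM$. Harnack's inequality, along a chain of $O(\sqrt M)$ discs of radius $c/M$, gives $v\ge e^{-C\sqrt M}$ on the side $t=0$ of the layer. The maximum principle then implies
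$$v\ge e^{-C\sqrt M}\big(\psi-e^{-M'R}\big)$$
in the layer. Hence $v(t,\gamma(t)-1/M)\ge e^{-M|t|}/\Lambda$ for $-B'\le t\le-t_*$. For these $t$ one has $v(t,\gamma(t))=0$, and (3.9) follows from the Harnack inequality and Hopf's lemma at scale $1/M$. ∎

*Proof of Proposition 3.2.* Let $J=[-B',-t_*]$. Let $\tilde v$ solve the same equation as $v$, with boundary values $(d/h_j)\,\omega(t)\,\partial_\sigma v$ on the upper boundary and $0$ elsewhere. Here $\omega$ is a fixed cut-off function, equal to $1$ on $J$ and supported in $(-B'-1,-t_*/2)$. Comparison with $e^{\pm Mt}$ and elliptic estimates give
$$|D^i\tilde v|\le\Lambda e^{-\varepsilon N}e^{-M|t|}\quad\text{for }i\le3,\ |t|\le R-1 .\tag{3.10}$$
Define $V_j$ as $e^{\Phi(x_j)-4\varepsilon N_j}(v+\tilde v)$, multiplied by a cut-off function of $t$ which equals $1$ for $|t|\le R-3$ and vanishes for $|t|\ge R-2$. Set
$$E=\exp\big(\Phi(x_j)-4\varepsilon N_j-M|t|\big),$$
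and let $A=\max\{e^\Phi,E\}$ for $|t|\le R$. By (3.8) and (3.10), $|D^iV_j|\le\Lambda E$ for $i\le3$. By (3.6) and (3.7),
$$\log E-\Phi\ \begin{cases}=\varepsilon N_j\big(Y(t)+O(\varepsilon)\big)&\text{if }-R\le t\le0\\ \le-4\varepsilon N_j-N_jt&\text{if }0\le t\le R.\end{cases}\tag{3.11}$$
In view of (3.2) and (3.3), it follows that
$$e^\Phi\le\Lambda e^{-4\varepsilon N}E\ \text{ on the crossing interval},\qquad E\le\Lambda e^{-3\varepsilon N}e^\Phi\ \text{ outside }J.\tag{3.12}$$
The properties of $A$ and assertion (i) are now clear, since $|F'|\le2N/h\le2N^2$.

Write $V=\operatorname{Im}e^F$. Outside the crossing intervals, $V$ vanishes for $y=H_0$, and there $\partial_yV=e^{\operatorname{Re}F}\operatorname{Re}F'$. Taylor's formula gives, on the corresponding part of $\Sigma$,
$$\partial_yV\ge e^\Phi,\qquad|V-d\,\partial_yV|\le\Lambda d^2e^\Phi .$$
For $t\in J$, inequalities (3.9) and (3.10) and the choice of $\tilde v$ give, on $\Sigma$,
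$$|\partial_yV_j|\ge E/\Lambda,\qquad|V_j-d\,\partial_yV_j|\le\Lambda\,d\,e^{-\varepsilon N}E .$$
By (3.12), on the part of $\Sigma$ where one of these two pairs of estimates is not available, the wave concerned and its gradient are bounded by $\Lambda e^{-3\varepsilon N}A$. Since $d=e^{-\varepsilon N}$ for $|t|\le R$, assertions (ii) and (iii) follow.

Finally, $L(V\sin w)=0$, and $L(V_j\sin m_jw)$ vanishes unless $R-3\le|t|\le R-2$. There, by (3.3) and (3.11), it is bounded by $\exp(\Phi-\varepsilon N_j(R-C))$. This proves (iv) if $R$ is large. ∎

## 4. An exact solution near an edge

We now correct $U$, in a way that is stable under small perturbations entering through $\Gamma$. Let $\Omega_0'=\Omega_0\cap\{x<X+26\}$. Denote by $\mathcal V$ the Banach space, with the supremum norm, of the functions $e\in C(\overline{\Omega_0'})$ which solve $Le=0$ in $\Omega_0'$ and vanish on $\partial\Omega_0\cap\overline{\Omega_0'}$.

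**Proposition 4.1.** *There exist $u_0\in C(\overline{\Omega_0})$, a bounded linear operator $\mathcal T:\mathcal V\to C(\overline{\Omega_0})$ and $\delta>0$ with the following properties.*

*(a) The functions $u_0$ and $\mathcal Te$ are annihilated by $L$ in $\Omega_0$, and vanish on $\partial\Omega_0$ outside $\Gamma\cup(\Sigma\cap\{x<X+21\})$. On $\Gamma$, the function $u_0$ changes sign and $\mathcal Te=0$.*

*(b) If $\|e\|\le\delta$, there exists a function $\zeta(x,w)\ge0$, vanishing for $x\ge X+21$, such that*
$$\Omega_\zeta=\{(x,y,w)\in\Omega_0:y<H(x)-\zeta(x,w)\}$$
*is a Lipschitz domain and $u=u_0+e+\mathcal Te$ vanishes on $\partial\Omega_\zeta\cap\{x<X+26\}$.*

*(c) For such $u$ and every $j\ge1$, the zeros of $u$ in $\Omega_\zeta\cap\{x<X\}$ at distance larger than $h_j/5$ from $\partial\Omega_\zeta$ form a set of area at least $h_j^{1-\alpha}$.*

The proof rests on three lemmas. For a function $v$ on $\Omega_0$ or on $\Sigma$, let $[v](x)$ be its $C^{1,1/2}$ norm on the part whose first coordinate differs from $x$ by at most $N(x)^{-2}$. On such a part, $A$, $e^\Phi$ and $e^N$ vary by bounded factors. Define the weight
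$$W(x)=e^{\Phi(x)-100N(x)}\ \text{ for }x\le X,\qquad W(x)=W(X)e^{-k(x-X)}\ \text{ for }x\ge X .$$
Then
$$|(\log W)'|\le3N/h,\qquad e^{-CN}A\le W\le e^{-100N}A .\tag{4.1}$$
Notice that $0<y<1.4$ in $\Omega_0$, so that $\cos y-\cos\frac32$ is a positive strict supersolution of $L$. Hence Dirichlet problems for $L$ in $\Omega_0$ and in its subdomains are uniquely solvable and obey the usual supremum bounds.

### 4.1. Interior errors

**Lemma 4.2.** *There is a linear operator $\mathcal K$ such that, if $|f|\le W$ in $\Omega_0$, then $\mathcal Kf\in C(\overline{\Omega_0})$ vanishes on $\partial\Omega_0\setminus(\Sigma\cap\{x<X+20\})$, and*
$$|\mathcal Kf|\le A,\qquad[\mathcal Kf]\le e^{-N}A\ \text{ for }x\le X+25,\qquad|L\mathcal Kf-f|\le W/4 .$$

*Proof.* Suppose first that $f$ is supported in $\{\bar x-h\le x\le\bar x\}$, where $\bar x\le X+3$ and $h,N$ are evaluated at $\bar x$. After the odd reflections, extend $f$ by zero to $\mathbb R^3$. Let $f_s=e^se^{s\Delta}f$ and $\tau=h^2/(20N)$. The function $v_1=-\int_0^\tau f_s\,ds$ satisfies $Lv_1=f-f_\tau$. The function $f_\tau$ is entire, and the formula for the heat kernel gives
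$$|f_\tau(P+iQ)|\le C\sup|f|\,\exp\Big(\frac{5N}{h^2}\big(|Q|^2-(|P_1-\bar x|-h)_+^2\big)\Big)\quad\text{for }P,Q\in\mathbb R^3 .$$
Set
$$v_2=\frac1{4\pi}\int_0^y\!\int_{\mathbb S^2}r\,f_\tau(x+ir\nu_1,\,y-r,\,w+ir\nu_2)\,e^{ir\nu_3}\,d\nu\,dr .$$
For an entire function $g(x,w)$, Kirchhoff's formula, applied to $g(x,w)e^{w'}$ at imaginary time, shows that
$$\frac y{4\pi}\int_{\mathbb S^2}g(x+iy\nu_1,w+iy\nu_2)e^{iy\nu_3}\,d\nu$$
is annihilated by $L$ and has Cauchy data $(0,g)$ on $y=0$. Duhamel's principle therefore gives $Lv_2=f_\tau$.

Thus $v=v_1+v_2$ is real, has the same symmetries as $f$, and solves $Lv=f$. For $|y|\le3h$ we have $|v|\le Ce^{45N}\sup|f|$, and $|v|\le Ce^{-35N}\sup|f|$ if in addition $|x-\bar x|\ge5h$. Multiply $v$ by a cut-off function of $x$ which equals $1$ for $|x-\bar x|\le6h$ and vanishes for $|x-\bar x|\ge7h$, and call the product $\mathcal Kf$. By interior estimates, on $\{|y|\le2h\}$,
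$$\|\mathcal Kf\|_{C^{1,1/2}}\le e^{46N}\sup|f|,\qquad|L\mathcal Kf-f|\le e^{-34N}\sup|f| .$$
By (4.1), $\sup|f|\le e^{25N}W$ on the support of $\mathcal Kf$. Partition $(0,X+3]$ into intervals of the above form and add the results, whose supports have bounded overlap. This treats the part of $f$ in $\{x\le X+3\}$, with an error at most $W/8$.

If $f$ is supported in $\{x\ge X+3\}$, solve $Lv=f$ in $\Omega_0$ with zero boundary values and set $\mathcal Kf=\xi v$. Here $\xi(x)$ is a fixed smooth function, equal to $0$ for $x\le X$ and to $1$ for $x\ge X+1$. Both $\sup|v|$ and the $C^{1,1/2}$ norm of $v$ on $\{X-1\le x\le X+29\}$ are at most $CW(X+3)$. The error $L(\xi v)-f$ is supported in $\{X\le x\le X+1\}$, where $W\ge e^{2k}W(X+3)$. The conclusion follows for large $k$. ∎

### 4.2. Boundary errors

A boundary error can be absorbed by moving the wall only where the normal derivative does not vanish. We move the errors to such places by changing only their high frequencies in $w$. On $\Sigma$, set $p=\partial_yU$ and $\hat p=p/\sqrt{a^2+b^2}$.

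**Lemma 4.3.** *There is a smooth function $\chi$ on $\Sigma$, even in $w$, such that $0\le\chi\le2$, $[\chi]\le\Lambda$ and $|\hat p|\ge N^{-20}$ on $\operatorname{supp}\chi$. Moreover, the Fourier series of $1-\chi(x,\cdot)$ contains only frequencies $|l|\ge5N(x)^4$.*

*Proof.* We use Nazarov's form of Turán's lemma [Na]: if $g(w)=\sum_{i=1}^4c_ie^{il_iw}$ with distinct integers $l_i$, and $E\subset[0,2\pi]$ has positive measure, then $\sum|c_i|\le C|E|^{-3}\sup_E|g|$, with $C$ absolute. It implies that
$$\big|\{w\in[0,2\pi]:|\hat p(x,w)|\le2N^{-20}\}\big|\le CN^{-20/3}.$$
On an $x$-interval of length comparable to $h$, choose an integer $\mu$ with $5N^4\le\mu\le20N^4$ and form
$$\prod_{i=1}^{\mu}\Big(1-\vartheta\big(N^{20}\hat p(x,w+2\pi i/\mu)\big)\Big).$$
This function is even and $2\pi/\mu$-periodic in $w$. It vanishes where $|\hat p|\le N^{-20}$, and its mean in $w$ is at least $1-C\mu N^{-20/3}\ge\frac12$. Divide it by its mean, and combine the quotients by a partition of unity in $x$. The bound on $[\chi]$ follows from Proposition 3.2 (i) and (ii). ∎

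Let $\Pi$ be the operator which multiplies the $l$-th Fourier coefficient in $w$ by $\vartheta(l/N(x)^4)$.

**Lemma 4.4.** *There is a linear operator $\mathcal E$ with the following property. Let $g$ be a function on $\Sigma$, odd in $w$, vanishing for $x\ge X+21$, and such that $[g]\le e^{-\varepsilon N/3}A$. Then $\mathcal Eg\in C(\overline{\Omega_0})$ vanishes on $\partial\Omega_0\setminus\Sigma$, and*
$$g+\mathcal Eg=\chi\,\Pi g\ \text{ on }\Sigma,\qquad[\mathcal Eg]\le\Lambda e^{-\varepsilon N/3}A,\qquad|L\mathcal Eg|\le W/4 .$$

*Proof.* The function $\chi\Pi g-g=(\chi-1)\Pi g+(\Pi g-g)$ contains only frequencies $|l|\ge N^4$, and its local norm $[\,\cdot\,]$ is at most $\Lambda e^{-\varepsilon N/3}A$. By a partition of unity in $x$, split it into pieces $g_I$ supported in intervals $I$ of length comparable to $N^{-2}$.

Solve $Lv=0$ in $\Omega_0\cap\{x\in5I\}$, with $v=g_I$ on $\Sigma$ and $v=0$ on the rest of the boundary. Then $|v|\le C\sup|g_I|$. The Fourier coefficient $v_l(x,y)$ solves $\Delta v_l=(l^2-1)v_l$ and vanishes unless $|l|\ge N^4/2$. Comparison with exponentials in $x$ gives
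$$|v_l|\le C\sup|g_I|\,\exp\big(-\sqrt{l^2-1}\,\operatorname{dist}(x,I)\big).$$
Summing over $l$, we obtain $|v|\le e^{-cN^2}\sup|g_I|$ for $x\notin2I$.

Multiply $v$ by a cut-off function of $x$ equal to $1$ on $3I$ and supported in $4I$, and let $\mathcal Eg$ be the sum of these products. Elliptic estimates at scale $N^{-2}$ give the bound on $[\mathcal Eg]$, and also $|L\mathcal Eg|\le\Lambda e^{-cN^2}A$. By (4.1), the last quantity is at most $W/4$. ∎

### 4.3. The nodal surface

*Proof of Proposition 4.1.* We apply $\mathcal E$ to functions on $\Omega_0$ through their traces on $\Sigma$. By Proposition 3.2, the trace of $U$ is bounded by $\Lambda dA$, and its derivatives up to order three by $\Lambda A$. Interpolation yields
$$[U|_\Sigma]\le\Lambda e^{-\varepsilon N/2}A\le e^{-\varepsilon N/3}A .\tag{4.2}$$
With $\xi$ as in the proof of Lemma 4.2, we look for a solution of the form
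$$u=U+\mathcal EU+\xi e+\mathcal Kf+\mathcal E\mathcal Kf .\tag{4.3}$$
The equation $Lu=0$ reads
$$f+\big(L\mathcal Kf-f+L\mathcal E\mathcal Kf\big)=-LU-L\mathcal EU-L(\xi e),$$
where the last term is supported in $\{X\le x\le X+1\}$ and is extended by zero. By Lemmas 4.2 and 4.4, the operator in parentheses has norm at most $\frac12$ for the norm $\|f/W\|_{L^\infty(\Omega_0)}$. Hence there is a unique solution $f$, and it is a bounded affine function of $e$.

Let $u_0$ be the function (4.3) for $e=0$, and set $\mathcal Te=u-u_0-e$. Since $(\xi-1)e=0$ for $x\ge X+1$, the function $\mathcal Te$ is defined on all of $\Omega_0$. On $\Gamma$ we have $u_0=\operatorname{Im}e^F\sin w$. Assertion (a) follows.

Choose $\delta$ so small that $\|e\|\le\delta$ implies $|L(\xi e)|\le W$, and $[\xi e]\le e^{-N}A$ for $x\le X+25$. Then $|f|\le6W$, and consequently
$$[u-U]\le\Lambda e^{-\varepsilon N/3}A\quad\text{for }x\le X+25 .\tag{4.4}$$
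Since $\Pi U=U$, we have $u=\chi\,(U+\Pi\mathcal Kf)$ on $\Sigma$.

Consider the open set $O=\{(x,w):x<X+24,\ |\hat p|>N^{-20}/2\}$, on which $|p|\ge A/\Lambda$. Put $\tilde u(x,w,r)=u(x,H(x)-r,w)$. Below, $o(1)$ denotes quantities which tend to zero uniformly as $k\to\infty$. The trace of $\Pi\mathcal Kf$ is at most $\Lambda e^{-N}A$, and vanishes where $\theta\ne1$. Hence Proposition 3.2 (iii) gives
$$\tilde u(x,w,0)=\chi\,d\,p\,(1+o(1))\quad\text{on }O .$$
For $(x,w)\in O$ and $0\le r\le e^{-\varepsilon N/2}$, Proposition 3.2 (i), (4.2) and (4.4) give
$$\partial_r\tilde u=-p\,(1+o(1)),\qquad|\nabla_{x,w}\tilde u|\le\Lambda e^{-\varepsilon N/3}A=o(1)|p| .$$
Therefore $\tilde u(x,w,\cdot)$ has exactly one zero $\zeta(x,w)$ in this range of $r$, and $0\le\zeta\le2\chi d$. The last display also shows that $\zeta$ is locally Lipschitz in $O$ with $|\nabla\zeta|=o(1)$. Outside $O$ we have $u=0$ on $\Sigma$, and we set $\zeta=0$. As $\chi d$ is supported in $O$, we conclude that $|\nabla\zeta|\le c_0/4$ almost everywhere, and that $u=0$ for $y=H-\zeta$.

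Extend $H-\zeta$ by $c_0x$ for $x\le0$. Since $H'\ge c_0/2$, the Lipschitz functions $y$ and $H-\zeta-y$ both increase at a uniformly positive rate in the directions $(1,c_0/16,\pm1/4)$. Thus, near each boundary point with $x<X+30$, the set $\Omega_\zeta$ is an intersection of Lipschitz epigraphs in a common direction, and hence is itself such an epigraph. Near $\overline\Gamma$ it is diffeomorphic to a box. This proves (b).

To prove (c), let $S/4\le t_j\le S/4+1$ and $\pi/4\le w\le3\pi/4$. Here the auxiliary waves vanish, $A=e^\Phi$, and $F'=k_j(1+O(\varepsilon^2))$ by (3.4). In particular, $\operatorname{Re}F=\Phi+O(\varepsilon^2N)$ on the whole cross-section, and (4.4) yields
$$u=e^{\operatorname{Re}F}\big(\sin(\operatorname{Im}F)\sin w+o(1)\big).$$
Hence $u$ changes sign at least $N_j/20$ times on each segment $h_j/4<y<h_j/2$. These segments are at distance larger than $h_j/5$ from $\partial\Omega_\zeta$. The area of a Borel set is at least the area of its orthogonal projection counted with multiplicity [Fe, 2.10.11]. The zeros thus have area at least
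$$\frac{N_j}{20}\cdot\frac\pi2\,h_j=\frac{\pi k}{40}\,h_j^{1-\alpha}\ge h_j^{1-\alpha}.\qquad∎$$

## 5. Proof of Theorem 2.1

The parameters of the previous sections are now fixed, and constants may depend on them. Write $\tilde x=x-X-30$, so that $\Gamma\subset\{\tilde x=0\}$. It remains to reproduce the values of $u_0$ on $\Gamma$, approximately and in a weak sense, by means of an eigenfunction of a larger domain.

*Step 1: point sources.* Let $u_1$ solve $Lu_1=0$ in $\Omega_0$, with $u_1=u_0$ on $\Gamma$ and $u_1=0$ on the rest of the boundary. Let $\mathcal P_P$ be the Poisson kernel of $L$ in $\Omega_0$ with pole $P\in\Gamma$. Since $\Gamma$ is flat, $P\mapsto\mathcal P_P$ is continuous from $\Gamma$ to $\mathcal V$. Approximate $u_0|_\Gamma$ uniformly by a compactly supported function, and then the Poisson integral by a Riemann sum. This gives finitely many points $Q_i\in\Gamma$ and numbers $c_i\ne0$, of both signs, such that
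$$\Big\|\sum_ic_i\mathcal P_{Q_i}-u_1\Big\|_{\mathcal V}<\delta/4 .$$

*Step 2: two chambers.* Choose smooth bounded domains $D_+,D_-\subset\{\tilde x>0\}$ with disjoint closures, such that:

- $D_\pm$ coincides with $\{\tilde x>0\}$ near each $Q_i$ with $\pm c_i>0$;
- $\partial D_\pm$ has a further flat portion, lying in $\{\tilde x>0\}$;
- $\lambda_1(D_\pm)=1$.

To obtain them, start from thin neighbourhoods of two disjoint trees joining the two groups of points, for which $\lambda_1>1$. Then inflate one end of each until $\lambda_1=1$.

Let $\phi$ be a positive first eigenfunction in $D_+$ and a negative one in $D_-$. It extends by odd reflection across the further flat portions. Enlarge $D_\pm$ to smooth domains $D_\pm'$ by adding a small bump over these portions. If the bumps are small, then
$$\lambda_1(D_\pm')<1<\lambda_2(D_\pm'),\tag{5.1}$$
the function $\phi$ solves $L\phi=0$ in $D'_\pm$, and its derivative normal to the flat portion does not vanish near the bump. Also, $\pm\phi\le0$ on $\partial D_\pm'$.

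By Hopf's lemma, $\partial_x\phi$ has the sign of $c_i$ near $Q_i$. Fix a large integer $\nu$, and replace each $Q_i$ by about $\nu c_i/\partial_x\phi(Q_i)$ distinct points of $\Gamma$ very close to it. We obtain points $P_1,\dots,P_m$ such that
$$\Big\|\frac1\nu\sum_i\partial_x\phi(P_i)\,\mathcal P_{P_i}-u_1\Big\|_{\mathcal V}<\delta/4 .\tag{5.2}$$

*Step 3: small openings.* For small $\rho>0$, translate $D_\pm'$ by $\rho$ in the $x$-direction. Join them to $\Omega_0$ by the cylinders $\{0\le\tilde x\le\rho\}$ over the discs of radius $\rho$ centred at the points $P_i$. The union $\Omega^\rho$ is a Lipschitz domain.

As $\rho\to0$, its Dirichlet eigenvalues converge to those of the disjoint union of $\Omega_0$, $D'_+$ and $D'_-$. One inequality is domain monotonicity. For the other, weak $H^1(\mathbb R^3)$ limits of functions in $H^1_0(\Omega^\rho)$ vanish outside the three pieces and have zero trace on $\{\tilde x=0\}$; Rellich's theorem and the min-max principle then apply. Since $\lambda_1(\Omega_0)>1$, it follows from (5.1) that, for small $\rho$,
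$$\lambda_3(\Omega^\rho)>1,\qquad\|v\|_{H^1}\le C\|Lv\|_{H^{-1}(\Omega^\rho)}\quad\text{for }v\in H^1_0(\Omega^\rho),\tag{5.3}$$
with $C$ independent of $\rho$. The trace embedding of $H^1(\mathbb R^3)$ into $L^4$ of a plane gives
$$\|v\|_{L^1(\mathsf D)}\le C\rho^{3/2}\|v\|_{H^1}\tag{5.4}$$
for each end disc $\mathsf D$ of a cylinder.

Let $\phi^\rho$ be the translate of $\phi$, extended by zero to $\Omega^\rho$. Then $L\phi^\rho$ is the surface measure on the discs at $\tilde x=\rho$, with density $\partial_x\phi^\rho$. Let $\psi^\rho\in H^1_0(\Omega^\rho)$ solve $L(\phi^\rho+\psi^\rho)=0$. By (5.3) and (5.4), $\|\psi^\rho\|_{H^1}\le C\rho^{3/2}$. We claim that, for some $c_*>0$,
$$\rho^{-3}\psi^\rho\to c_*\sum_i\partial_x\phi(P_i)\,\mathcal P_{P_i}\quad\text{in }\mathcal V .\tag{5.5}$$

Let $\mathcal N$ be the union of $\{\tilde x<0\}$, $\{\tilde x>1\}$ and a cylinder of radius $1$ joining them. In the completion of $C_c^\infty(\mathcal N)$ for the Dirichlet norm, let $\Psi$ be such that $-\Delta\Psi$ is the surface measure on the end disc at $\tilde x=1$. Then $\Psi>0$ in $\mathcal N$. Let $c_*$ be its integral over the end disc at $\tilde x=0$.

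Given $\tau>0$, choose $\Psi_\tau\in C_c^\infty(\mathcal N)$ with $\|\nabla(\Psi-\Psi_\tau)\|_{L^2}<\tau$, and put
$$\psi^\rho_\tau=\rho\sum_i\partial_x\phi(P_i)\,\Psi_\tau\big((\,\cdot-P_i)/\rho\big).$$
For small $\rho$, this function belongs to $H^1_0(\Omega^\rho)$. A test function in $\Omega^\rho$, multiplied by a fixed cut-off function near $P_i$, is admissible in $P_i+\rho\mathcal N$. By scaling and (5.4), we therefore have
$$\|L(\psi^\rho-\psi^\rho_\tau)\|_{H^{-1}}\le C\tau\rho^{3/2}+C_\tau\rho^{5/2}.$$
The second term accounts for the zero-order part of $L$ and for the variation of $\partial_x\phi$ over the discs. By (5.3) and (5.4), $\|\psi^\rho-\psi_\tau^\rho\|_{L^1(\Gamma)}\le C\tau\rho^3+C_\tau\rho^4$. In $\Omega_0$, the function $\psi^\rho$ is the Poisson integral of its trace on $\Gamma$. Letting $\rho\to0$ and then $\tau\to0$ proves (5.5).

*Step 4: matching.* Let $g\in C(\overline{\Omega_0})$ solve $Lg=0$ in $\Omega_0$ and vanish on $\Gamma$. Extend it by zero to $\Omega^\rho$. Then $Lg$ is a surface measure on the discs at $\tilde x=0$, with density at most $C\sup|g|$. Let $\mathcal Bg\in H^1_0(\Omega^\rho)$ solve $L(g+\mathcal Bg)=0$. By (5.3), (5.4) and the Poisson representation,
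$$\|\mathcal Bg\|_{H^1}+\|\mathcal Bg\|_{\mathcal V}\le C\rho^{3/2}\sup|g| .$$
By this estimate, (5.2) and (5.5), the contraction principle shows that, for small $\rho$, the equation
$$e=\frac{\psi^\rho}{c_*\nu\rho^3}-u_1+\mathcal B(u_0-u_1+\mathcal Te)$$
has a solution $e\in\mathcal V$ with $\|e\|\le\delta$. Define
$$u=\frac{\phi^\rho+\psi^\rho}{c_*\nu\rho^3}+(I+\mathcal B)(u_0-u_1+\mathcal Te).$$
Then $Lu=0$ in $\Omega^\rho$, and $u$ is continuous up to the boundary. It vanishes on $\partial\Omega^\rho$, except on $\Sigma\cap\{x<X+21\}$ and on the two bumps. In $\Omega_0'$ it equals $u_0+e+\mathcal Te$, so that Proposition 4.1 applies.

Near the bumps, $c_*\nu\rho^3u-\phi^\rho$ vanishes on the boundary and, by elliptic estimates, tends to zero in $C^1$. Hence, in a fixed neighbourhood of each bump, $\pm u$ is strictly increasing along the inner normal of the flat portion, nonpositive on the boundary, and positive at a fixed distance inside. It therefore vanishes on a Lipschitz graph, which lies in the closure of the chamber and agrees with its boundary away from the bump.

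*Step 5: conclusion.* Remove from $\Omega^\rho$ the closed layers cut off by these two graphs and by the surface $y=H-\zeta$. What remains is a bounded Lipschitz domain $\Omega\supset\Omega_\zeta$. The function $u$ is continuous on $\overline\Omega$, vanishes on $\partial\Omega$ and solves $-\Delta u=u$. It is thus a Dirichlet eigenfunction. Since $u$ changes sign, $\lambda_1(\Omega)<1$. By (5.3), $\lambda_3(\Omega)\ge\lambda_3(\Omega^\rho)>1$. Hence $\lambda_2(\Omega)=1$, and this eigenvalue is simple.

Given a small $r$, choose $j$ such that $qh_j<5r\le h_j$. Proposition 4.1 (c) gives
$$\mathcal H^2(Z_r(u))\ge c\,r^{1-\alpha}.$$
As $\alpha>\beta+1$, inequality (2.1) follows for $n=3$.

For $n>3$, take the Lipschitz domain $\Omega\times(0,1)^{n-3}$. Since $\lambda_2(\Omega)-\lambda_1(\Omega)<3\pi^2$, its second eigenvalue is simple, with eigenfunction $u\prod_{i=4}^n\sin(\pi x_i)$. The same lower bound holds for its nodal set, with a different constant $c$, and (2.1) follows again. ∎

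## 6. Sharpness of the result

*Proof of Proposition 2.2.* The function $v(x,s)=u(x)e^{\sqrt\lambda s}$ is harmonic in $\Omega\times\mathbb R$. Normalize it so that $|v|\le1$ in $\Omega\times(-1,1)$. Cover $\{x\in\Omega:\operatorname{dist}(x,\partial\Omega)>r\}$ by at most $Cr^{-n}$ balls of radius $r/100$ centred in this set, and consider the balls of $\mathbb R^{n+1}$ with the same centres and radii.

Since $\Omega$ is Lipschitz, each of them is joined to a fixed ball by a Harnack chain of at most $C\log(2/r)$ balls. Iterating the three spheres inequality along the chain shows that the supremum of $|v|$ on each is at least $\exp(-Cr^{-\gamma})$, for some $\gamma=\gamma(\Omega)$.

For a harmonic function $v$ in a ball $B_{8\varrho}\subset\mathbb R^{n+1}$, one has [DF1, Lin]
$$\mathcal H^n(\{v=0\}\cap B_{2\varrho})\le C\varrho^n\Big(1+\log\frac{\sup_{B_{8\varrho}}|v|}{\sup_{B_\varrho}|v|}\Big).$$
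As $\{v=0\}=Z(u)\times\mathbb R$, each ball of the covering contains a part of $Z(u)$ of measure at most $Cr^{n-1-\gamma}$. Summing gives $\mathcal H^{n-1}(Z_r(u))\le Cr^{-1-\gamma}$. ∎
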